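\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\newcommand{\moy}[1]{\langle\,#1\,\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
\textbf{\Large The Heisenberg spin chain at the isotropic point:}

\textbf{\Large superdiffusion and the dynamical exponent $3/2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
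Spin transport in the isotropic spin-1/2 Heisenberg chain is expected to be superdiffusive, with dynamical exponent $3/2$. We prove two results in this direction. The first concerns an open chain of $N$ sites at infinite temperature, with arbitrary boundary fields, whose couplings follow a Lipschitz profile vanishing at both ends; the profile may be constant in the bulk. We show that the relaxation time of every non-trivial macroscopic mode of the magnetization lies between two constant multiples of $N^{3/2}$. The second concerns the uniform chain in the thermodynamic limit, at any non-zero temperature and for either sign of the coupling. We show that the maximum of the Green--Kubo spin diffusion coefficient up to time $T$ is at least $cT^{1/4}$, the conjectured growth being $T^{1/3}$. Both proofs use the monodromy matrix at large spectral parameter. The first also requires an inverse scattering theorem for Brownian potentials, which we prove.
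\end{abstract}

\section{Introduction}

Open spin chains with general boundary fields are studied in large part as models of transport. They are integrable through the reflection algebra \cite{Skl88}, and separation of variables gives their spectrum and the scalar products of their states. Kitanine, Maillet, Niccoli and Terras \cite{KMNT} obtained determinant formulas for these scalar products as a step towards the correlation functions and the dynamics. The static part of this programme has since advanced, see for instance \cite{NT,BBR}. The dynamical part is much less developed, because at non-zero temperature a time-dependent correlation function involves exponentially many eigenstates.

A central question in the dynamics concerns the isotropic point. Numerical studies \cite{Zni11,LZP17,LZP19} indicate that a fluctuation of the magnetization of size $\ell$ relaxes in a time of order $\ell^{3/2}$, instead of the diffusive $\ell^2$. Equivalently, the time-dependent diffusion coefficient should grow like $t^{1/3}$. The exponent has been measured in a magnetic crystal, in cold atoms and on a quantum processor \cite{Sch21,Wei22,Ros24}. It has been explained by scaling arguments in generalized hydrodynamics, where it comes from large bound states that behave as classical solitons \cite{GV19,Bul20,DGIV20}; see the review \cite{BGI21}.

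Much less has been proved. Prosen \cite{Pro14} used a Yangian generator to bound the diffusion constant from below by a positive number at high temperature. A further bound, in terms of the Drude weight in a small field, was given in \cite{MKP17}. It diverges at the isotropic point when evaluated by the thermodynamic Bethe ansatz \cite{IDMP18}. Bounds on superdiffusive exponents were derived in \cite{Doy22} under clustering assumptions on the dynamics. To our knowledge, neither the exponent $3/2$ nor any power-law divergence of the diffusion coefficient has been established for a Heisenberg chain.

We first consider an open chain with smooth boundaries in the sense of \cite{VW93,GKN09}: the couplings may be uniform in the bulk, and they decrease to zero over a macroscopic distance at each end. The boundary fields are arbitrary and the temperature is infinite. For this chain we determine the exponent exactly (Theorem~\ref{th-main}). The magnetization profile is frozen at times much shorter than $N^{3/2}$, and each of its non-trivial modes has changed at times of order $N^{3/2}$.

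We then consider the uniform chain in the thermodynamic limit, at any non-zero temperature. We prove that its Green--Kubo coefficient diverges at least with the power $1/4$ (Theorem~\ref{th-GK}). This establishes superdiffusion for the usual model, but falls short of the expected power $1/3$, and we obtain no matching upper bound in this case.

We use the monodromy matrix, as in \cite{KMNT}, but not the eigenstates. By Sutherland's equation \cite{Sut70}, its commutator with the Hamiltonian involves only the differences of successive couplings. When the spectral parameter is of order $\sqrt N$, this commutator is of order $N^{-3/2}$, and the matrix itself converges to the monodromy matrix of a Brownian path. The main step is to recover the path from this matrix. Our argument borrows the hyperbolic development of paths from \cite{HL10}, and the use of the Phragm\'en--Lindel\"of principle from Borg--Marchenko theory \cite{Ben01}. The full signature is known to determine a Brownian path \cite{LQ13}, but here only a $2\times2$ image of it is available. For the uniform chain we start from the operator used in \cite{Pro14}, cut it off, and correct it by means of the time-integrated current. The resulting variational bound is in the spirit of the one proved for the asymmetric exclusion process in \cite{LQSY04}, which has the same exponent $1/4$.

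Section~\ref{sec-model} introduces the model. In Section~\ref{sec-evol} we compute the time derivative of the monodromy matrix, and in Section~\ref{sec-lim} its continuum limit. Section~\ref{sec-relax} contains the two main theorems. The inverse problem is solved in Appendix~\ref{app-inv}, and the estimates needed for the uniform chain are proved in Appendix~\ref{app-est}.

\section{The open spin-1/2 Heisenberg chain}
\label{sec-model}

Let $\sigma_n=(\sigma_n^1,\sigma_n^2,\sigma_n^3)$ be the Pauli matrices at site $n$. We consider the Hamiltonian
\begin{equation}\label{H}
H=\sum_{n=1}^{N-1}J_n\,\sigma_n\cdot\sigma_{n+1}+h_-\cdot\sigma_1+h_+\cdot\sigma_N ,
\qquad h_\pm\in\R^3 .
\end{equation}
The \emph{uniform chain} has $J_n=1$. It is the isotropic point of the model of \cite{KMNT}. The \emph{chain with smooth boundaries} has
\begin{equation}\label{smooth}
J_n=J(n/N),\qquad J(0)=J(1)=0,\qquad |J(x)-J(x')|\le K|x-x'| ,
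\end{equation}
for a fixed real function $J$ on $[0,1]$. Examples are $J(x)=\sin\pi x$ and $J(x)=\min\{1,x/a,(1-x)/a\}$ with $a>0$ as small as one wishes.

We write $A(t)=e^{itH}Ae^{-itH}$ and $\cL A=i[H,A]$. With $j_n=2\,\sigma_n\times\sigma_{n+1}$, one has
\begin{equation}\label{bond}
\begin{gathered}
i[\sigma_n\cdot\sigma_{n+1},\sigma_{n+1}]=-i[\sigma_n\cdot\sigma_{n+1},\sigma_n]=j_n,\\
i[\sigma_n\cdot\sigma_{n+1},\sigma_n\times\sigma_{n+1}]=4(\sigma_n-\sigma_{n+1}).
\end{gathered}
\end{equation}
Thus $J_nj_n$ is the spin current through the bond $(n,n+1)$.

The infinite temperature state is the normalized trace $\moy{\cdot}$. We put $\|A\|=\moy{A^*A}^{1/2}$ and denote the operator norm by $\|A\|_\infty$. To a real function $g$ on $[0,1]$ we associate the mode of the magnetization
\begin{equation}
m_N(g)=\frac1{\sqrt N}\sum_{n=1}^Ng(n/N)\,\sigma_n^3 .
\end{equation}
Its relaxation is measured by
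\begin{equation}\label{delta}
\delta_N(g,t)=\|m_N(g)(t)-m_N(g)\|,
\end{equation}
so that $\delta_N(g,t)^2=2\moy{m_N(g)^2}-2\moy{m_N(g)(t)\,m_N(g)}$.

Finally, let $\tau=(\tau^1,\tau^2,\tau^3)$ be the Pauli matrices of an auxiliary space labelled $0$, and $P_{0n}=\frac12(1+\tau\cdot\sigma_n)$ the permutation operator. The Lax operator
\begin{equation}\label{Lax}
L_n=e^{i\theta\,\tau\cdot\sigma_n}=e^{-i\theta}\,(\cos2\theta+i\sin2\theta\,P_{0n})
\end{equation}
is proportional to the rational $R$-matrix with spectral parameter $\cot2\theta$. We take this parameter of order $\sqrt N$ and define
\begin{equation}\label{mon}
M_N(z)=L_2L_3\cdots L_{N-1},\qquad \theta=z/\sqrt N,\quad z\in\R .
\end{equation}
This is a unitary $2\times2$ matrix with operator entries. The two end sites are left out so that it commutes with the boundary fields. For such matrices, $\|\cdot\|$ includes the normalized trace over the auxiliary space.

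\section{Time evolution of the monodromy matrix}
\label{sec-evol}

\subsection{Equation of motion}

For $2\le n\le N-1$ put
\[
\widetilde\sigma_n=(L_2\cdots L_{n-1})\,(\tau\cdot\sigma_n)\,(L_2\cdots L_{n-1})^{-1}.
\]
The following is a form of Sutherland's equation \cite{Sut70}.

\begin{proposition}\label{prop-Suth}
For $2\le n\le N-2$,
\begin{equation}\label{Suth}
i[\sigma_n\cdot\sigma_{n+1},M_N(z)]=-i\sin^2(2\theta)\,(\widetilde\sigma_n-\widetilde\sigma_{n+1})\,M_N(z).
\end{equation}
Moreover the operators $\widetilde\sigma_n$ are mutually orthogonal, and $\|\widetilde\sigma_n\|^2=3$.
\end{proposition}

\begin{proof}
We have $\sigma_n\cdot\sigma_{n+1}=2P_{n,n+1}-1$. The permutation $P_{n,n+1}$ commutes with $P_{0n}+P_{0,n+1}$, and $[P_{n,n+1},P_{0n}P_{0,n+1}]=P_{0n}-P_{0,n+1}$. Hence
\[
i[\sigma_n\cdot\sigma_{n+1},L_nL_{n+1}]=2\sin(2\theta)\,e^{-i\theta}(L_{n+1}-L_n).
\]
In each of the two terms we restore the missing Lax operator by means of
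\[
e^{-i\theta}=\Big(\cos2\theta-\tfrac i2\sin2\theta\,(1+\tau\cdot\sigma_m)\Big)L_m ,
\]
with $m=n$ in the first term and $m=n+1$ in the second. The scalar parts cancel and \eqref{Suth} follows.

If $m<n$, the only factor of $\widetilde\sigma_m\widetilde\sigma_n$ that acts on site $n$ is $\tau\cdot\sigma_n$, whose trace over that site vanishes. Finally $\|\widetilde\sigma_n\|=\|\tau\cdot\sigma_n\|=\sqrt3$.
\end{proof}

\subsection{Slow operators}

Let $\mathcal P$ be the set of non-commutative polynomials in finitely many symbols standing for the entries of the monodromy matrix at real values of $z$, and for their adjoints. For $P\in\mathcal P$, we denote by $P_N$ the operator obtained by substituting the entries of $M_N(z)$.

\begin{proposition}\label{prop-slow}
For the chain with smooth boundaries and arbitrary fields $h_\pm$,
\begin{equation}\label{slowM}
\|\cL M_N(z)\|\le K\,(14z^2+36|z|)\,N^{-3/2}.
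\end{equation}
Consequently, for each $P\in\mathcal P$ there is a constant $C_P$, independent of $N$ and of $h_\pm$, such that $\|\cL P_N\|\le C_PN^{-3/2}$.
\end{proposition}

\begin{proof}
The boundary fields commute with $M_N(z)$. The first bond has $|J_1|\le K/N$, and
\[
\|[\sigma_1\cdot\sigma_2,M_N(z)]\|_\infty\le6\|L_2-1\|_\infty\le18|\theta| .
\]
The last bond is treated in the same way, so these two bonds contribute at most $36K|z|N^{-3/2}$.

Set $J'_n=J_n$ for $2\le n\le N-2$ and $J'_1=J'_{N-1}=0$. By \eqref{Suth}, the remaining bonds contribute
\[
-i\sin^2(2\theta)\sum_{n=2}^{N-1}(J'_n-J'_{n-1})\,\widetilde\sigma_n\,M_N(z).
\]
Here $|J_n'-J_{n-1}'|\le2K/N$ and $\sin^22\theta\le4z^2/N$. By orthogonality, the norm of this expression is at most $8\sqrt3\,Kz^2N^{-3/2}$. This proves \eqref{slowM}. The last statement follows from the Leibniz rule, since the entries of $M_N(z)$ have operator norm at most $1$.
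\end{proof}

\section{Continuum limit of the monodromy matrix}
\label{sec-lim}

\subsection{The Brownian monodromy matrix}

Let $B=(B^1,B^2,B^3)$ be a standard Brownian motion on $[0,1]$. For $z\in\mathbb C$, let $M_{[a,x]}(z)$ solve the Stratonovich equation
\begin{equation}\label{SDE}
dM_{[a,x]}=iz\,M_{[a,x]}\,\tau\cdot\circ\,dB(x),\qquad M_{[a,a]}=1,
\end{equation}
and put $M(z)=M_{[0,1]}(z)$. These matrices have determinant $1$, and they are unitary for real $z$.

In terms of the iterated It\^o integrals $I_p$ of $\tau\cdot dB$ over $[a,x]$,
\begin{equation}\label{chaos}
M_{[a,x]}(z)=e^{-3z^2(x-a)/2}\sum_{p\ge0}(iz)^pI_p,\qquad \E\operatorname{tr}I_p^*I_p=\frac{2\,(3(x-a))^p}{p!}.
\end{equation}
Hence $M_{[a,x]}$ is almost surely an entire function of $z$. For $P\in\mathcal P$, we denote by $P_\infty$ the random variable obtained by substituting the entries of $M(z)$.

Let $P$ be a monomial of degree $p$. Operators on different sites commute, so $P_N$ is an entry of a matrix
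\[
\mathbf M_N=\mathbf L_2\cdots\mathbf L_{N-1},
\]
where $\mathbf L_n$ is the tensor product, over $p$ auxiliary spaces, of Lax operators or of their entrywise adjoints. Let $X_a$ be the sum over these spaces of the corresponding matrices $iz\tau^a$ or of their complex conjugates, and put $\cD=\frac12\sum_aX_a^2$. By the product rule, $P_\infty$ is the same entry of the matrix $\mathbf M$ obtained by solving $d\mathbf M=\mathbf M\sum_aX_a\circ dB^a$ on $[0,1]$. In the next statement $\moy{\cdot}$ is applied to each entry.

\begin{proposition}\label{prop-lim}
Uniformly in $n$ such that the sites involved lie in $[2,N-1]$, and with $x=n/N$,
\begin{align}
\moy{\mathbf M_N}&=e^{\cD}+O(N^{-1/2}),\label{lim0}\\
N^{1/2}\moy{\sigma_n^3\,\mathbf M_N}&=e^{x\cD}X_3\,e^{(1-x)\cD}+O(N^{-1/2}),\label{lim1}\\
N\moy{(\sigma_n\times\sigma_{n+1})^3\,\mathbf M_N}&=e^{x\cD}[X_1,X_2]\,e^{(1-x)\cD}+O(N^{-1/2}).\label{lim2}
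\end{align}
Moreover, for every $P\in\mathcal P$ and $u\in[0,1]$,
\begin{equation}\label{limnorm}
\lim_{N\to\infty}\|m_N(1_{[0,u]})-P_N\|^2=\E\,|B^3(u)-P_\infty|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We have the expansion
\[
\mathbf L_n=1+N^{-1/2}\sum_aX_a\sigma_n^a+N^{-1}Z_n+O(N^{-3/2}),\qquad\moy{Z_n}=\cD .
\]
Indeed it holds for a single Lax operator and for its entrywise adjoint, and it is preserved by tensor products because $\moy{\sigma_n^a\sigma_n^b}=\delta_{ab}$. Hence
\[
\moy{\mathbf L_n}=1+\cD/N+O(N^{-3/2}),\qquad
\moy{\sigma_n^a\mathbf L_n}=N^{-1/2}X_a+O(N^{-1}).
\]
The trace factorizes over the sites, which gives \eqref{lim0}--\eqref{lim2}. On the other hand, It\^o's formula gives
\[
\E\,\mathbf M=e^{\cD},\qquad \E\,[B^3(u)\mathbf M]=\int_0^ue^{x\cD}X_3\,e^{(1-x)\cD}\,dx .
\]
Expanding the square in \eqref{limnorm} and comparing term by term concludes the proof.
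\end{proof}

\subsection{Reconstruction of the magnetization}

\begin{theorem}\label{th-inv}
The path $(B(u))_{0\le u\le1}$ is, up to null sets, measurable with respect to the $\sigma$-field $\mathcal G$ generated by the matrices $M(z)$, $z\in\R$.
\end{theorem}

The proof is given in Appendix~\ref{app-inv}. For the spin chain it has the following consequence.

\begin{corollary}\label{cor-approx}
Let $g$ be of bounded variation and let $\varepsilon>0$. There is $P\in\mathcal P$ such that
\[
\limsup_{N\to\infty}\|m_N(g)-P_N\|\le\varepsilon .
\]
\end{corollary}

\begin{proof}
The variables $P_\infty$ form an algebra of bounded functions which is closed under conjugation and generates $\mathcal G$. They are therefore dense in $L^2(\mathcal G)$. For $g=1_{[0,u]}$, the claim follows from Theorem~\ref{th-inv} and \eqref{limnorm}.

A general $g$ is a uniform limit of step functions, and $\|m_N(g)\|\le\sup|g|$. A step function is a linear combination of functions $1_{[0,u]}$, apart from finitely many values, which contribute $O(N^{-1/2})$.
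\end{proof}

\section{Relaxation of the magnetization}
\label{sec-relax}

\subsection{The chain with smooth boundaries}

\begin{theorem}\label{th-main}
Consider the chain \eqref{H}, \eqref{smooth} at infinite temperature, with arbitrary fields $h_\pm$, which may depend on $N$. Let $g$ be a real right-continuous function of bounded variation on $[0,1]$.
\begin{enumerate}
\item[(i)] The mode $m_N(g)$ is frozen below the time scale $N^{3/2}$:
\begin{equation}
\lim_{s\to0}\ \limsup_{N\to\infty}\ \sup_{|t|\le sN^{3/2}}\delta_N(g,t)=0 .
\end{equation}
\item[(ii)] Suppose that the measure $J\,dg$ is not zero. Then there is $c>0$ such that, for all large $N$,
\begin{equation}
\frac1t\int_0^t\delta_N(g,t')\,dt'\ge c\qquad\text{for all }\ t\ge N^{3/2}/c .
\end{equation}
\end{enumerate}
\end{theorem}

If $J$ does not vanish in $(0,1)$, the hypothesis of (ii) only excludes the total magnetization. In particular the theorem applies to modes supported in a region where the couplings are uniform.

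\begin{proof}
Write $m=m_N(g)$ and $\delta(t)=\delta_N(g,t)$.

(i) Choose $P$ as in Corollary~\ref{cor-approx}. The evolution preserves the norm, so Proposition~\ref{prop-slow} gives
\[
\delta(t)\le2\|m-P_N\|+C_P\,|t|\,N^{-3/2}.
\]
Let $N\to\infty$, then $s\to0$, then $\varepsilon\to0$.

(ii) We look for a slow operator which overlaps with $\cL m$. Let $F$ be the matrix element of $M_N(z_1)\otimes M_N(z_2)$ between the singlet vector of the two auxiliary spaces, on the left, and the triplet vector of weight zero, on the right. Then $\|F\|\le1$ and $\|\cL F\|\le CN^{-3/2}$.

By \eqref{bond},
\[
\cL m=N^{-1/2}\sum_{n=2}^{N-2}\Big(g\big(\tfrac{n+1}N\big)-g\big(\tfrac nN\big)\Big)J_n\,j_n^3+\dots
\]
The omitted terms have zero partial trace over site $1$ or over site $N$, so they do not contribute to $\moy{(\cL m)F}$. In the notation of Proposition~\ref{prop-lim},
\[
\cD=-\tfrac32(z_1^2+z_2^2)-z_1z_2\,\tau_1\cdot\tau_2,\qquad
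[X_1,X_2]=-2i\,(z_1^2\tau_1^3+z_2^2\tau_2^3).
\]
The operator $\tau_1\cdot\tau_2$ equals $-3$ on the singlet and $1$ on the triplet. Hence \eqref{lim2} gives
\begin{multline}\label{overlap}
\lim_{N\to\infty}N^{3/2}\moy{(\cL m)F}\\
=-4i\,(z_1^2-z_2^2)\,e^{-\frac32(z_1^2+z_2^2)-z_1z_2}\int_0^1e^{4z_1z_2x}J(x)\,dg(x).
\end{multline}
A non-zero measure has a non-zero Laplace transform, so we can fix real $z_1,z_2$ for which this limit is not zero. Since $\moy{(\cL m)F}=-\moy{m\,\cL F}$, we then have $|\moy{m\,\cL F}|\ge c_0N^{-3/2}$ for some $c_0>0$ and all large $N$.

Integrating $\frac d{dt}\moy{m(t)F}=-\moy{m(t)\,\cL F}$, we find
\[
t\,\moy{m\,\cL F}=-\moy{(m(t)-m)F}-\int_0^t\moy{(m(t')-m)\,\cL F}\,dt' .
\]
Therefore
\[
c_0\,t\,N^{-3/2}\le2\sup|g|+CN^{-3/2}\int_0^t\delta(t')\,dt' ,
\]
which proves (ii).
\end{proof}

\begin{corollary}
Suppose that $J\,dg\neq0$, and let $T_N(g,\varepsilon)$ be the first positive time at which $\delta_N(g,t)\ge\varepsilon$. For every small enough $\varepsilon>0$ there are $c_1,c_2>0$ such that, for all large $N$,
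\begin{equation}
c_1N^{3/2}\le T_N(g,\varepsilon)\le c_2N^{3/2}.
\end{equation}
Moreover, every subsequence of the correlation functions
\[
s\mapsto\moy{m_N(g)(sN^{3/2})\,m_N(g)}
\]
has a further subsequence which converges locally uniformly, and each limit is continuous and non-constant.
\end{corollary}

\begin{proof}
The bounds follow from (i) and (ii). The correlation functions are uniformly bounded, and their values at $s$ and $s'$ differ by at most $\sup|g|\,\delta_N(g,(s-s')N^{3/2})$. By (i), the Arzel\`a--Ascoli argument applies. By (ii), no limit is constant.
\end{proof}

\begin{rem}
For $h_\pm=0$, one mode can be shown to decorrelate completely. By \eqref{bond}, the Yangian generator $Y=\sum_{m<n}\sigma_m\times\sigma_n$ satisfies $\cL Y=4\sum_n(J_n-J_{n-1})\sigma_n$, and $\|Y^3\|\le N$. With $g(n/N)=N(J_n-J_{n-1})$, we get
\[
\Big\|\frac1t\int_0^tm_N(g)(t')\,dt'\Big\|\le\frac{N^{3/2}}{2t}
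\qquad\text{for all }N\text{ and }t>0 .
\]
For $J(x)=\sin\pi x$, this mode is asymptotically proportional to the lowest Fourier mode $\cos\pi x$.
\end{rem}

\subsection{The uniform chain}

We now take $J_n=1$ and let both ends of the chain go to infinity. Fix an inverse temperature $\beta\in\R$; negative values describe the ferromagnet. The Gibbs states converge to a state $\omega$, and the dynamics to a dynamics on the chain indexed by $\mathbb Z$. Neither limit depends on $h_\pm$. The state $\omega$ is invariant under the dynamics, the shift $S$ and the global rotations \cite{Ara69,BR}.

Below, $C$ and $c$ denote positive constants depending only on $\beta$. We write $j=j_0$, and $E_r$ for the normalized partial trace over the sites outside $[-r,r]$. We use two classical estimates. The first is Araki's theorem \cite{Ara69}: if $A$ is supported in $(-\infty,0]$ and $A'$ in $[r,\infty)$, then
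\begin{equation}\label{clust}
|\omega(AA')-\omega(A)\omega(A')|\le Ce^{-cr}\|A\|_\infty\|A'\|_\infty .
\end{equation}
The second is the Lieb--Robinson bound \cite{LR72,BR}: for some $v\ge1$,
\begin{equation}\label{LR}
\|j(t)-E_rj(t)\|_\infty\le Ce^{v|t|-r}.
\end{equation}

All operators below transform as vectors under rotations. For two such operators, $\omega(A^a)=0$ and $\omega(A^aV^b)=0$ for $a\ne b$. They are also quasi-local, in the sense that $\|A-E_rA\|_\infty$ decreases faster than any power of $r$. For $|k|\le\pi$ we set
\begin{equation}
(A,V)_k=\sum_{n\in\mathbb Z}e^{-ikn}\,\omega\big((A^3)^*\,S^nV^3\big),\qquad\|A\|_k^2=(A,A)_k .
\end{equation}
This form is non-negative and invariant under the dynamics, and $\cL$ is skew-symmetric for it. By \eqref{clust}, $\|A\|_k\le C\sqrt r\,\|A\|_\infty$ when $A$ is supported in $[-r,r]$. We write $A\simeq V$ when $A-V$ is a finite sum of terms $X-S^nX$; then $\|A-V\|_0=0$.

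Put
\begin{equation}
\cJ(t)=\int_0^tj(t')\,dt',\qquad W(t)=\|\cJ(t)\|_0^2 .
\end{equation}
By the continuity equation, $W(t)$ is the increase of the mean square width $\sum_nn^2\Re\omega(\sigma^3_n(t)\sigma^3_0)$ between the times $0$ and $t$. The Green--Kubo coefficient, not divided by the susceptibility, is
\begin{equation}
D(t)=\frac{W(t)}{2t}=\int_0^t\Big(1-\frac{t'}t\Big)\sum_n\Re\omega\big(j_n^3(t')\,j_0^3\big)\,dt' .
\end{equation}

\begin{theorem}\label{th-GK}
For every $\beta\in\R$ there is $c>0$ such that, for all large $T$,
\begin{equation}
\sup_{0<t\le T}D(t)\ge c\,T^{1/4}.
\end{equation}
In particular spin transport is not diffusive, and a bound $W(t)=O(t^{2/\zeta})$ can hold only if $\zeta\le8/5$.
\end{theorem}

\begin{proof}
Let $T$ be large and put
\begin{equation}\label{def-d}
d=\max\Big\{1,\sup_{0<t\le T}W(t)/t\Big\},\qquad\ell=\lceil T^{3/4}\rceil .
\end{equation}
We must show that $d\ge cT^{1/4}$, so we may suppose that $d\le T^{1/4}$.

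\emph{The truncated Yangian generator.} Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\begin{equation}\label{def-Y}
Y=\sum_{r\ge1}\phi(r)\,\sigma_0\times\sigma_r,\qquad\phi(r)=\chi(r/\ell).
\end{equation}
Up to shifts, $\cL Y$ is the commutator of the single bond $(0,1)$ with $\sum_nS^nY$. By \eqref{bond}, the pair $(0,1)$ contributes $4(\sigma_0-\sigma_1)\simeq0$, and the other pairs give
\begin{equation}\label{LY}
\cL Y\simeq\sum_n\psi(n)\,j\times\sigma_n,\qquad
\psi(n)=\begin{cases}\phi(n-1)-\phi(n),&n\ge2,\\ \phi(-n)-\phi(1-n),&n\le-1,\end{cases}
\end{equation}
with $\psi(0)=\psi(1)=0$. The function $\psi$ is supported in $\ell\le|n|\le2\ell$. With $\nabla\psi(n)=\psi(n+1)-\psi(n)$ and $|\cdot|_2$ the $\ell^2(\mathbb Z)$ norm,
\begin{equation}\label{psi}
|\nabla^p\psi|_2\le C\ell^{-p-1/2},\qquad p=0,1,2 .
\end{equation}
By Lemma~\ref{lem-Y}, $\|Y\|_0\le C\sqrt\ell$, and $\Re(j,Y)_0$ tends to a limit $\kappa>0$ as $\ell\to\infty$.

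\emph{The correction.} We remove the fast part of the current from \eqref{LY}. The operator $U(t)=t^{-1}\int_0^t\cJ(t')\,dt'$ satisfies
\begin{equation}\label{decomp}
j=\cJ(t)/t-\cL U(t).
\end{equation}
Take $s=\ell/(20v)$ and $r=\lfloor\ell/10\rfloor-1$, and define
\[
\hat u=E_rU(s),\qquad\hat\jmath=j+\cL\hat u .
\]
Both operators are supported in $[-\ell/10,\ell/10]$. Write $U(s)-\hat u$ as the sum of the terms $(E_{r'+1}-E_{r'})U(s)$ over $r'\ge r$, and apply \eqref{LR}. This shows that $\hat u-U(s)$ and $\hat\jmath-\cJ(s)/s$ are $O(e^{-c\ell})$, both in operator norm and in every norm $\|\cdot\|_k$. Hence $\|\hat u\|_\infty\le C\ell$ and $\|\hat\jmath\|_\infty\le C$, and Lemma~\ref{lem-k} gives
\begin{equation}\label{corr}
\|\hat u\|_k\le C\sqrt{d\ell}\,(1+\ell|k|),\qquad\|\hat\jmath\|_k\le C\sqrt{d/\ell}\,(1+\ell|k|).
\end{equation}

Our test operator is
\[
Z=Y+\sum_n\psi(n)\,\hat u\times\sigma_n .
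\]
From \eqref{LY} and $\cL\sigma_n=j_{n-1}-j_n$, we get
\[
\cL Z\simeq\sum_n\psi(n)\,\hat\jmath\times\sigma_n+\sum_n\nabla\psi(n)\,\hat u\times j_n .
\]
Lemma~\ref{lem-prod}, together with \eqref{psi} and \eqref{corr}, gives
\[
\|Z-Y\|_0\le C\sqrt d,\qquad\|\cL Z\|_0\le C\sqrt d/\ell,\qquad|(j,Z-Y)_0|\le Ce^{-c\ell}.
\]
In particular $\|Z\|_0\le C\sqrt\ell$, since $d\le\ell$.

\emph{Conclusion.} We pair \eqref{decomp} at $t=T$ with $Z$. Both $\|\cJ(T)\|_0$ and $\|U(T)\|_0$ are at most $\sqrt{dT}$. For large $T$ we obtain
\begin{align*}
\frac\kappa2\le|(j,Z)_0|&\le\frac{\|\cJ(T)\|_0}T\,\|Z\|_0+\|U(T)\|_0\,\|\cL Z\|_0\\
&\le C\sqrt{\frac{d\ell}T}+C\,\frac{d\sqrt T}\ell
\ \le\ C\big(dT^{-1/4}\big)^{1/2}+C\,dT^{-1/4}.
\end{align*}
Thus $d\ge cT^{1/4}$.
\end{proof}

\section{Conclusion}

We have shown that the dynamical exponent of the Heisenberg chain with smooth boundaries is exactly $3/2$ at infinite temperature. One factor $N^{-1}$ in the rate comes from the spectral parameter, which must be of order $\sqrt N$ for the monodromy matrix to resolve the macroscopic fluctuations. The remaining factor $N^{-1/2}$ is the size of those fluctuations. We have also shown that the uniform chain is superdiffusive at every non-zero temperature.

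The sharp exponent for the uniform chain remains open. With abrupt ends, the differences of the couplings are of order one at two sites, and Proposition~\ref{prop-slow} fails. In the proof of Theorem~\ref{th-GK}, the loss comes from the correction $\hat u$, which uses the dynamics only up to times of order $\ell$ rather than $\ell^{3/2}$. It would also be interesting to prove that the scaling limit in Theorem~\ref{th-main} is unique, and to compare its short-time behaviour in the bulk with the Kardar--Parisi--Zhang scaling function observed in \cite{LZP19}.

\appendix

\section{The inverse problem for the Brownian monodromy matrix}
\label{app-inv}

We prove Theorem~\ref{th-inv}. Let $B'$ be a copy of $B$ which is conditionally independent of $B$ given $\mathcal G$. Primes denote the objects built from $B'$. Almost surely $M'(z)=M(z)$ for all rational $z$, hence for all complex $z$. Fix $u\in(0,1]$. Since
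\[
\E|B(u)-B'(u)|^2=2\,\E\big|B(u)-\E[B(u)\,|\,\mathcal G]\big|^2,
\]
it suffices to prove that $B(u)=B'(u)$ almost surely.

Write $M=A\,\Gamma$, with $A=M_{[0,u]}$ and $\Gamma=M_{[u,1]}$. Define
\begin{equation}
G=A^{-1}A'=\Gamma\,\Gamma'^{-1},\qquad\varphi(z)=\log\|G(z)\|_\infty .
\end{equation}
The matrix $G$ is entire and has determinant $1$. So $\varphi$ is continuous, subharmonic and non-negative, and it vanishes on $\R$. By \eqref{chaos}, $G(z)=1+iz\,\tau\cdot(B'(u)-B(u))+O(z^2)$, whence
\[
\varphi(i\gamma)=\gamma\,|B'(u)-B(u)|+O(\gamma^2)\qquad(\gamma\downarrow0).
\]
It is therefore enough to show that $\varphi=0$ in the upper half-plane. Throughout, $z=\alpha+i\gamma$ with $\gamma>0$, and $e$ is the row vector $(1,0)$.

\subsection{Growth of a row}

\begin{lemma}\label{lem-row}
One has $\log|eA(z)|=2\gamma^2u+\gamma\,\cN(z)$, where $\cN(z)$ is a centred Gaussian variable of variance $u$. For every bounded random variable $\Xi$ and every real $t$,
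\begin{equation}\label{mixing}
\E\big[\Xi\,e^{it\cN(z)}\big]\longrightarrow\E[\Xi]\,e^{-t^2u/2}\qquad\text{as }|z|\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $w(x)=eM_{[0,x]}(z)$, and let $\mathbf n=w\tau w^*/|w|^2$, a unit vector of $\R^3$. The It\^o form of \eqref{SDE} is $dw=iz\,w\,\tau\cdot dB-\frac32z^2w\,dx$. It gives
\begin{align}
d\log|w|&=-\gamma\,\mathbf n\cdot dB+2\gamma^2dx,\notag\\
d\mathbf n&=-2\gamma\big(dB-(\mathbf n\cdot dB)\,\mathbf n\big)+2\alpha\,dB\times\mathbf n-4|z|^2\,\mathbf n\,dx .\label{dn}
\end{align}
Thus $\cN(z)=-\int_0^u\mathbf n\cdot dB$, which is Gaussian by L\'evy's theorem.

The martingale part of \eqref{dn} has total quadratic variation $8|z|^2dx$. Integrating \eqref{dn} over an interval $I$ therefore shows that $\int_I\mathbf n\,dx=O(1/|z|)$ in $L^2$.

Let $f$ be a deterministic step function with values in $\R^3$, and put $b=f-t\,\mathbf n\,1_{[0,u]}$. Since $b$ is bounded and adapted,
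\[
\E\exp\Big(i\int b\cdot dB+\frac12\int|b|^2dx\Big)=1 .
\]
The variable $\int|b|^2dx$ is bounded, and by the previous estimate it tends to $\int|f|^2dx+t^2u$ in probability. This proves \eqref{mixing} for $\Xi=\exp(i\int f\cdot dB)$. Such variables span a dense subspace of the square integrable functions of $B$. For a general $\Xi$, replace it by $\E[\Xi\,|\,B]$.
\end{proof}

The same statement holds for $A'$, with a variable $\cN'(z)$.

\subsection{Comparison of the two factorizations}

\begin{lemma}\label{lem-comp}
For every $z$ in the upper half-plane,
\begin{equation}\label{comp}
\E\,\Big|\varphi(z)-\gamma\,|\cN(z)-\cN'(z)|\Big|\le2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a uniformly distributed unit column vector of $\mathbb C^2$, independent of $(B,B')$. Put
\[
a=eA,\qquad a'=eA',\qquad y=\Gamma\xi,\qquad y'=\Gamma'\xi ,
\]
so that $aG=a'$ and $Gy'=y$. Let
\[
\rho=\frac{|a'|}{|a|}=e^{\gamma(\cN'-\cN)},\qquad
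\lambda=\frac{|ay|}{|a|\,|y|},\qquad\lambda'=\frac{|a'y'|}{|a'|\,|y'|}.
\]
The law of $\Gamma$ is invariant under conjugation by $SU(2)$, and $\Gamma$ is independent of $A$. So the direction of $y$ is uniform and independent of $a$, and $\lambda^2$ is uniform on $[0,1]$. The same holds for $\lambda'^2$.

Choose $V,V'\in SU(2)$ with $a=|a|\,eV$ and $a'=|a'|\,eV'$. Denote the components of $Vy$ by $y_1,y_2$, and those of $V'y'$ by $y_1',y_2'$. The matrix $VGV'^{-1}$ has first row $(\rho,0)$ and determinant $1$, and it maps $V'y'$ to $Vy$. Hence
\[
VGV'^{-1}=\rho\begin{pmatrix}1&0\\y_2/y_1&0\end{pmatrix}+\frac1\rho\begin{pmatrix}0&0\\-y_2'/y_1'&1\end{pmatrix}.
\]
The two matrices on the right have norms $1/\lambda$ and $1/\lambda'$. Therefore
\[
|\log\rho|\le\varphi(z)\le|\log\rho|+\log\frac2{\lambda\lambda'} .
\]
The last term has mean $1+\log2<2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-inv}}

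\emph{Linear growth.} For integers $R\ge1$ set
\[
\mu(R)=\frac2{\pi R}\int_0^\pi\varphi(Re^{i\vartheta})\sin\vartheta\,d\vartheta,\qquad\nu=\liminf_{R\to\infty}\mu(R).
\]
Lemmas~\ref{lem-row} and~\ref{lem-comp} give $\E\varphi(z)\le2+2\gamma$. So $\E\mu(R)$ is bounded, and $\E\nu<\infty$ by Fatou's lemma.

On the circular arc, the Poisson kernel of the upper half-disc of radius $R$, seen from $z$, is
\[
\frac{2\gamma\sin\vartheta}{\pi R}\,\big(1+O(|z|/R)\big).
\]
Since $\varphi$ is subharmonic and vanishes on $\R$, we get $\varphi(z)\le\gamma\,\mu(R)(1+O(|z|/R))$. Letting $R\to\infty$,
\begin{equation}\label{type}
\varphi(z)\le\nu\,\Im z\qquad\text{in the upper half-plane.}
\end{equation}
It remains to prove that $\nu=0$ almost surely.

By \eqref{type}, $\mu(R)\le\nu$ for every $R$. Hence $\mu(R)\to\nu$, almost surely and in $L^1$. Now
\[
\nu-\mu(R)=\frac2\pi\int_0^\pi\Big(\nu-\frac{\varphi(Re^{i\vartheta})}{R\sin\vartheta}\Big)\sin^2\vartheta\,d\vartheta ,
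\]
and the integrand is non-negative. We can therefore choose deterministic points $z_R$, of modulus $R$ and argument in $[\pi/4,3\pi/4]$, such that $\varphi(z_R)/\Im z_R\to\nu$ in $L^1$. By \eqref{comp},
\begin{equation}\label{gap}
|\cN(z_R)-\cN'(z_R)|\longrightarrow\nu\qquad\text{in }L^1 .
\end{equation}

\emph{Vanishing of $\nu$.} The point is that two Gaussian variables with the same law cannot differ by a fixed non-zero amount in absolute value. Suppose that the support of the law of $\nu$ contains a point $\nu_0>0$. Put $t=\pi/\nu_0$, and let $\Xi$ be the indicator of the event $|\nu-\nu_0|<\varepsilon$, which has positive probability. For real $x,x'$,
\[
|e^{itx}+e^{itx'}|\le t\,\big|\,|x-x'|-\nu_0\big| .
\]
Apply this to $\cN(z_R)$ and $\cN'(z_R)$, multiply by $\Xi$ and take expectations. By \eqref{mixing} and \eqref{gap}, the limit $R\to\infty$ gives
\[
2\,e^{-t^2u/2}\,\E[\Xi]\le t\,\varepsilon\,\E[\Xi].
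\]
This is false for small $\varepsilon$. Hence $\nu=0$ almost surely, which proves the theorem.\qed

\section{Estimates for the uniform chain}
\label{app-est}

We use the notation of Section~5.2.

\subsection{Dependence on the wave number}

The quantity $W(t)$ refers to wave number zero. The following lemma shows that it also controls wave numbers of order $1/t$.

\begin{lemma}\label{lem-k}
Let $d$ be as in \eqref{def-d}. For $0<t\le T$ and $|k|\le\pi$,
\[
\|\cJ(t)\|_k\le C\sqrt{d\,(1+t)}\,(1+t|k|).
\]
\end{lemma}

\begin{proof}
Put $\gamma_t(n)=\Re\omega(\cJ^3(t)\,S^n\cJ^3(t))$ and
\[
F_t(k)=\tfrac12\big(\|\cJ(t)\|_k^2+\|\cJ(t)\|_{-k}^2\big)=\sum_n\gamma_t(n)\cos kn .
\]
Then $F_t\ge0$ and $F_t(0)=W(t)\le dt$. Define
\[
q_t(k)=\frac{F_t(k)-W(t)}{1-\cos k}=-\sum_n\gamma_t(n)\,\frac{1-\cos kn}{1-\cos k},\qquad a(t)=\sup_k|q_t(k)| .
\]
The fraction in the last sum is a trigonometric polynomial of degree less than $|n|$, bounded by $n^2$.

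Approximating $\cJ(t)$ by $E_{\lfloor|n|/3\rfloor}\cJ(t)$ and using \eqref{clust} and \eqref{LR}, we get
\[
|\gamma_t(n)|\le Ct^2\big(e^{vt-|n|/3}+e^{-c|n|}\big).
\]
Hence $a(t)\le C$ for $t\le4$. For $t\ge4$, the function $q_t$ differs by at most $C$ from a trigonometric polynomial of degree $r=\lceil6vt\rceil$.

The operator $\cJ(t)$ is the sum of four time translates of $\cJ(t/4)$. By the triangle inequality,
\[
0\le F_t(k)\le16F_{t/4}(k)\le4dt+16\,a(t/4)\,(1-\cos k).
\]
Therefore, for $t\ge4$,
\[
|q_t(k)|\le Cd\,t^3+16\,a(t/4)\qquad\text{when }\ \frac1{2r}\le|k|\le\pi .
\]
A trigonometric polynomial $p$ of degree $r$ satisfies Bernstein's inequality $\sup|p'|\le r\sup|p|$. So $\sup|p|$ is at most twice the supremum of $|p|$ over $|k|\ge1/(2r)$. Since $d\ge1$, we conclude that
\[
a(t)\le Cd\,t^3+32\,a(t/4),\qquad4\le t\le T .
\]
As $32<4^3$, iteration gives $a(t)\le Cd\,t^3$ for $1\le t\le T$. For these values of $t$, the lemma follows from
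\[
\|\cJ(t)\|_k^2\le2F_t(k)\le2dt+a(t)\,k^2 .
\]
For $t\le1$ it follows from the same inequality and $a(t)\le C$.
\end{proof}

\subsection{Products of distant operators}

\begin{lemma}\label{lem-prod}
Let $\ell\ge20$. Let $A$ be a vector operator supported in $[-\ell/10,\ell/10]$, with
\[
\|A\|_\infty\le\ell^2,\qquad\|A\|_k\le a\,(1+\ell|k|)\quad\text{for }|k|\le\pi .
\]
Let $V$ be $\sigma_0$ or $j_0$. Let $\psi$ be a real function bounded by $2$ and supported in $\ell-1\le|n|\le2\ell+1$. Then $O=\sum_n\psi(n)\,A\times S^nV$ satisfies
\[
\|O\|_0\le Ca\,\big(|\psi|_2+\ell\,|\nabla\psi|_2\big)+Ce^{-c\ell},\qquad|(j,O)_0|\le Ce^{-c\ell}.
\]
\end{lemma}

\begin{proof}
By the triangle inequality we may treat separately the two products $A^1S^nV^2$ and $A^2S^nV^1$, and the two halves of the support of $\psi$. We take $n>0$; the other half is symmetric. We drop the component indices. Each of $A$, $V$ and $A\,S^nV$ has zero mean.

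Consider the four-point function
\[
\omega\big((A\,S^nV)^*\,S^p(A\,S^{n'}V)\big),
\]
with $n,n'$ in the support of $\psi$. We compare it with the product
\[
\omega(A^*S^pA)\;\omega(V^*S^{p+n'-n}V).
\]
There are three cases.
\begin{itemize}
\item If $|p|\le\ell/2$, the two copies of $A$ lie to the left of the two copies of $V$, at distance at least $\ell/4$. By \eqref{clust}, the two expressions differ by $O(e^{-c\ell})$.
\item If $\ell/2<|p|\le5\ell$, one copy of $A$ lies to the left of the three other operators, at distance at least $\ell/4$. Both expressions are then $O(e^{-c\ell})$.
\item If $|p|>5\ell$, the two products $A\,S^nV$ and $S^p(A\,S^{n'}V)$ are at distance at least $|p|-3\ell$. Both expressions are then $O(e^{-c|p|})$.
\end{itemize}
Powers of $\ell$ have been absorbed in the exponentials.

Multiply by $\psi(n)\psi(n')$ and sum over $p,n,n'$. By Parseval's identity, the squared norm of the part of $O$ under consideration is
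\[
\int_{-\pi}^\pi|\hat\psi(k)|^2\,\|A\|_{-k}^2\,\|V\|_k^2\,\frac{dk}{2\pi}+O(e^{-c\ell}).
\]
Since $\|V\|_k\le C$ and $|k|\le\frac\pi2|e^{ik}-1|$, the first bound follows.

For the second bound, consider $\omega(S^pj\cdot A\,S^nV)$. If $p\le\ell/2$, the operator $S^nV$ is isolated on the right. If $p>\ell/2$, the operator $A$ is isolated on the left. If $|p|>5\ell$, the operator $S^pj$ is itself isolated, at distance at least $|p|-3\ell$. Applying \eqref{clust} and summing gives the result.
\end{proof}

\subsection{Norm and overlap of the Yangian generator}

\begin{lemma}\label{lem-Y}
The operator \eqref{def-Y} satisfies $\|Y\|_0\le C\sqrt\ell$. As $\ell\to\infty$, $\Re(j,Y)_0$ converges to a number $\kappa>0$. One has $\kappa=4$ for $\beta=0$, and
\begin{equation}\label{kappa}
\kappa=-\frac4\beta\sum_{r\ge1}r\,s(r),\qquad s(r)=\omega(\sigma_0^3\sigma_r^3),\qquad\text{for }\beta\neq0 .
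\end{equation}
\end{lemma}

\begin{proof}
\emph{The norm.} The quantity $\|Y\|_0^2$ is a sum of four-spin expectation values. Order the four sites, and let $g_1,g_2,g_3\ge0$ be the successive gaps. Each triple of gaps occurs a bounded number of times.

The outer spins have zero mean, so each term is $O(e^{-c\max(g_1,g_3)})$. If $g_2>2\ell$, the middle gap separates the two vector products, which also have zero mean, so the term is $O(e^{-cg_2})$ as well. Summing over the gaps gives $\|Y\|_0^2\le C\ell$.

\emph{The overlap.} For $\beta=0$, only $r=1$ contributes, and $(j,Y)_0=4$. Let $\beta\ne0$. For Hermitian local operators $A$ and $A'$,
\begin{equation}\label{FDT}
\big|\omega(i[A,A'])+\beta\Re\omega\big((\cL A)A'\big)\big|\le\frac{\beta^2}2\,\omega\big((\cL A)^2\big)^{1/2}\,\omega\big((\cL A')^2\big)^{1/2}.
\end{equation}
Indeed, consider a finite chain with energies $\epsilon_a$ and Gibbs weights $\rho_a$, and put $x_{ab}=\beta(\epsilon_a-\epsilon_b)/2$. The expression inside the modulus is
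\[
i\sum_{a,b}(\rho_a+\rho_b)\,(x_{ab}-\tanh x_{ab})\,A_{ab}A'_{ba}.
\]
The bound follows from $|x-\tanh x|\le x^2$ and the Cauchy--Schwarz inequality. It passes to the infinite chain because all the operators are local.

Let $f$ be smooth and compactly supported, with $\int f'^2=1$. We apply \eqref{FDT} to
\[
A=\sum_nf(n/R)\,\sigma_n^3,\qquad A'=\sum_nf'(n/R)\,S^nY^3 ,
\]
and let $R\to\infty$ at fixed $\ell$. Here $\cL A=\sum_n\big(f(\frac{n+1}R)-f(\frac nR)\big)j_n^3$. Moreover $(\sigma_n\times\sigma_{n+r})^3$ commutes with $\sigma_n^3+\sigma_{n+r}^3$, and
\[
\omega\big(i[\sigma_{n+r}^3,(\sigma_n\times\sigma_{n+r})^3]\big)=4s(r).
\]
Using \eqref{clust}, we obtain in the limit
\[
\Big|\,4\sum_{r\ge1}r\,\phi(r)\,s(r)+\beta\Re(j,Y)_0\Big|\le\frac{\beta^2}2\,\|j\|_0\,\|\cL Y\|_0 .
\]
By \eqref{LY}, \eqref{psi} and Lemma~\ref{lem-prod} with $A=j$, we have $\|\cL Y\|_0\le C\ell^{-1/2}$. This proves the convergence and \eqref{kappa}.

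\emph{The sign.} First, $\beta s(1)<0$. Indeed, the pressure equals the entropy per site of $\omega$, which is at most $\log2$, minus $3\beta s(1)$. It is strictly larger than $\log2$, as one sees by using a product of two-site Gibbs states in the variational principle.

If $\beta<0$, the Gibbs weight of a finite chain without boundary fields is a combination of permutation operators with non-negative coefficients. The trace of $\sigma_0^3\sigma_r^3$ times a permutation is non-negative. Hence $s(r)\ge0$ for all $r$, and $\kappa>0$.

If $\beta>0$, reflection positivity \cite{DLS78} states that the form
\[
Q(f,f')=-\sum_{m,n\ge0}f_m\,f'_n\,s(m+n+1)
\]
is non-negative on finitely supported real sequences. By \eqref{clust}, it extends to bounded sequences. For the constant sequence $\mathbf 1$ we have $Q(\mathbf 1,\mathbf 1)=\beta\kappa/4$, so $\kappa\ge0$. If $\kappa$ were zero, the Cauchy--Schwarz inequality would give $Q(\mathbf 1,f)=0$ for every $f$. Then $\sum_{r>n}s(r)=0$ for all $n\ge0$, so $s(1)=0$, a contradiction.
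\end{proof}

\begin{thebibliography}{99}

\bibitem{Skl88} E.~K.~Sklyanin, Boundary conditions for integrable quantum systems, J. Phys. A 21 (1988) 2375.

\bibitem{KMNT} N.~Kitanine, J.~M.~Maillet, G.~Niccoli and V.~Terras, The open XXZ spin chain in the SoV framework: scalar product of separate states, J. Phys. A 51 (2018) 485201.

\bibitem{NT} G.~Niccoli and V.~Terras, On correlation functions for the open XXZ chain with non-longitudinal boundary fields: the case with a constraint, arXiv:2208.10097.

\bibitem{BBR} T.~Bargheer, T.~Batmunkh and P.~Ryan, Boundary one-point functions in the open XXZ spin chain with generic integrable boundaries, arXiv:2610.27062.

\bibitem{Zni11} M.~\v Znidari\v c, Spin transport in a one-dimensional anisotropic Heisenberg model, Phys. Rev. Lett. 106 (2011) 220601.

\bibitem{LZP17} M.~Ljubotina, M.~\v Znidari\v c and T.~Prosen, Spin diffusion from an inhomogeneous quench in an integrable system, Nat. Commun. 8 (2017) 16117.

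\bibitem{LZP19} M.~Ljubotina, M.~\v Znidari\v c and T.~Prosen, Kardar--Parisi--Zhang physics in the quantum Heisenberg magnet, Phys. Rev. Lett. 122 (2019) 210602.

\bibitem{Sch21} A.~Scheie et al., Detection of Kardar--Parisi--Zhang hydrodynamics in a quantum Heisenberg spin-1/2 chain, Nat. Phys. 17 (2021) 726.

\bibitem{Wei22} D.~Wei et al., Quantum gas microscopy of Kardar--Parisi--Zhang superdiffusion, Science 376 (2022) 716.

\bibitem{Ros24} E.~Rosenberg et al., Dynamics of magnetization at infinite temperature in a Heisenberg spin chain, Science 384 (2024) 48.

\bibitem{GV19} S.~Gopalakrishnan and R.~Vasseur, Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains, Phys. Rev. Lett. 122 (2019) 127202.

\bibitem{Bul20} V.~B.~Bulchandani, Kardar--Parisi--Zhang universality from soft gauge modes, Phys. Rev. B 101 (2020) 041411.

\bibitem{DGIV20} J.~De~Nardis, S.~Gopalakrishnan, E.~Ilievski and R.~Vasseur, Superdiffusion from emergent classical solitons in quantum spin chains, Phys. Rev. Lett. 125 (2020) 070601.

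\bibitem{BGI21} V.~B.~Bulchandani, S.~Gopalakrishnan and E.~Ilievski, Superdiffusion in spin chains, J. Stat. Mech. (2021) 084001.

\bibitem{Pro14} T.~Prosen, Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators, Phys. Rev. E 89 (2014) 012142.

\bibitem{MKP17} M.~Medenjak, C.~Karrasch and T.~Prosen, Lower bounding diffusion constant by the curvature of Drude weight, Phys. Rev. Lett. 119 (2017) 080602.

\bibitem{IDMP18} E.~Ilievski, J.~De~Nardis, M.~Medenjak and T.~Prosen, Superdiffusion in one-dimensional quantum lattice models, Phys. Rev. Lett. 121 (2018) 230602.

\bibitem{Doy22} B.~Doyon, Diffusion and superdiffusion from hydrodynamic projections, J. Stat. Phys. 186 (2022) 25.

\bibitem{VW93} M.~Veki\'c and S.~R.~White, Smooth boundary conditions for quantum lattice systems, Phys. Rev. Lett. 71 (1993) 4283.

\bibitem{GKN09} A.~Gendiar, R.~Krcmar and T.~Nishino, Spherical deformation for one-dimensional quantum systems, Prog. Theor. Phys. 122 (2009) 953.

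\bibitem{Sut70} B.~Sutherland, Two-dimensional hydrogen bonded crystals without the ice rule, J. Math. Phys. 11 (1970) 3183.

\bibitem{HL10} B.~Hambly and T.~Lyons, Uniqueness for the signature of a path of bounded variation and the reduced path group, Ann. of Math. 171 (2010) 109.

\bibitem{Ben01} C.~Bennewitz, A proof of the local Borg--Marchenko theorem, Commun. Math. Phys. 218 (2001) 131.

\bibitem{LQ13} Y.~Le~Jan and Z.~Qian, Stratonovich's signatures of Brownian motion determine Brownian sample paths, Probab. Theory Relat. Fields 157 (2013) 209.

\bibitem{LQSY04} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T.~Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, Commun. Math. Phys. 244 (2004) 455.

\bibitem{Ara69} H.~Araki, Gibbs states of a one dimensional quantum lattice, Commun. Math. Phys. 14 (1969) 120.

\bibitem{BR} O.~Bratteli and D.~W.~Robinson, Operator Algebras and Quantum Statistical Mechanics 2, 2nd ed., Springer, 1997.

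\bibitem{LR72} E.~H.~Lieb and D.~W.~Robinson, The finite group velocity of quantum spin systems, Commun. Math. Phys. 28 (1972) 251.

\bibitem{DLS78} F.~J.~Dyson, E.~H.~Lieb and B.~Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. 18 (1978) 335.

\end{thebibliography}

\end{document}
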